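# Sharp bounds for all Steklov eigenvalues on the annulus and the Möbius band

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the supremum of the $k$-th normalized Steklov eigenvalue over all metrics on the annulus and on the Möbius band, for every $k$, and show that it is not attained when $k\ge2$. This answers two questions of Fraser and Schoen. We also compute the supremum in every conformal class whose modulus is at least the critical one. For $k=1$ this proves a conjecture of Karpukhin and Métras.

## 1. Introduction

Let $0=\sigma_0<\sigma_1\le\cdots$ be the Steklov eigenvalues of a compact surface with boundary and smooth metric $g$. Put $\bar\sigma_k=\sigma_kL$, where $L$ is the boundary length. Let $t_0\in(1.199,1.2)$ be the positive solution of $t=\coth t$.

**Previous results.** On the disk, $\sup\bar\sigma_k=2\pi k$, by Weinstock [W], Hersch–Payne–Schiffer [HPS] and Girouard–Polterovich [GP]. Fraser and Schoen [FS2] proved that $\max\bar\sigma_1$ is $4\pi/t_0$ on the annulus and $2\pi\sqrt3$ on the Möbius band. The maximizers are the critical catenoid and the critical Möbius band.

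For $k\ge2$, the suprema over $S^1$-invariant metrics were found by Fan–Tam–Yu [FTY] and Fraser–Sargent [FSa]. For arbitrary metrics, the best upper bounds known to us are

- $\bar\sigma_k\le2\pi(k+1)$ on the annulus, by Karpukhin [K];
- $\bar\sigma_k\le8\pi k$ on the Möbius band, by Medvedev [M].

Fraser and Schoen [FS3, §5] showed that attaching $k-1$ disks to the maximizer of $\bar\sigma_1$ beats every invariant metric. They asked, for each of the two surfaces, whether this construction gives the supremum, and suggested that no maximizer exists. We prove both statements.

**Theorem A.** *For every $k\ge1$,*
$$
\sup_{\text{annuli}}\bar\sigma_k=\frac{4\pi}{t_0}+2\pi(k-1),\qquad
\sup_{\text{Möbius bands}}\bar\sigma_k=2\pi\sqrt3+2\pi(k-1).
$$
*For $k\ge2$, neither supremum is attained by a smooth metric.*

This follows from a result for individual conformal classes. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Every Riemannian annulus or Möbius band is conformal to one of the flat surfaces
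$$
\mathbb A_T=[0,T]\times\mathbb T,\qquad 
\mathbb M_\tau=([-\tau,\tau]\times\mathbb T)\big/\big((t,\theta)\sim(-t,\theta+\pi)\big).
$$
Put $T_0=2t_0$ and define $\tau_0$ by $\coth\tau_0=\sqrt3$. Call the surface *long* if $T\ge T_0$, respectively $\tau\ge\tau_0$, and *short* otherwise. Define
$$
s(\mathbb A_T)=\begin{cases}(\coth T-1/T)^{-1},&T\ge T_0,\\ 2/t_0,&T\le T_0,\end{cases}
\qquad
s(\mathbb M_\tau)=\begin{cases}\coth\tau,&\tau\ge\tau_0,\\ \sqrt3,&\tau\le\tau_0.\end{cases}
$$
These functions are continuous and nonincreasing, with values in $(1,2)$.

**Theorem B.** *Let $\Sigma$ be $\mathbb A_T$ or $\mathbb M_\tau$, and let $k\ge1$. Every smooth metric $g=F^2(dt^2+d\theta^2)$ on $\Sigma$ satisfies*
$$
\bar\sigma_k(g)\le2\pi\big(k-1+s(\Sigma)\big).\tag{1}
$$
*If $\Sigma$ is long, the right side is the supremum over the conformal class. Equality holds in (1) if and only if $k=1$, $\Sigma$ is long, and $F|_{\partial\Sigma}$ is a constant multiple of a crossing density, as defined in §2.*

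For $k=1$ on long annuli, this proves the conjecture of Karpukhin and Métras [KM] that their stretched catenoids are conformally maximal. The proof does not use [FS2], so it also gives an elementary proof of the first-eigenvalue bounds there.

**Method.** As in [FSa], which builds on [FS1, FTY], the invariant problem splits into Fourier modes, and its critical metrics occur where two modes cross. For metrics without symmetry, a unimodular multiplier removes the nonconstant part of the boundary density, and an index count then produces test functions. What remains are explicit inequalities between adjacent Fourier modes. The simplest case of the count is a complex form of the harmonic conjugate argument of [HPS, YY, K].

## 2. Reformulation

Identify functions on $\partial\Sigma$ with maps $\mathbb T\to\mathbb C^\ell$, where $\ell=1$ for $\mathbb M_\tau$ and $\ell=2$ for $\mathbb A_T$. Inner products use the measure $d\theta/2\pi$. Write $D=-i\partial_\theta$, and $A[x]=\langle Ax,x\rangle$ for a matrix or operator $A$.

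The flat Dirichlet-to-Neumann operator $\Lambda$ is a Fourier multiplier with symbol $\Lambda(n)=\Lambda(-n)$. On $\mathbb M_\tau$,
$$
\Lambda(n)=n\tanh n\tau\quad(n\text{ even}),\qquad \Lambda(n)=n\coth n\tau\quad(n\text{ odd}).
$$
On $\mathbb A_T$,
$$
\Lambda(n)=\frac1{\gamma_n}\begin{pmatrix}\cosh nT&-1\\-1&\cosh nT\end{pmatrix},\qquad \gamma_n=\frac{\sinh nT}{n},\quad\gamma_0=T.
$$
For $n\ge0$, set
$$
\begin{aligned}
q&=e^{-2\tau},& W_n&=1+(-q)^n&&\text{on }\mathbb M_\tau,\\
q&=e^{-T},& W_n&=\begin{pmatrix}1&q^n\\q^n&1\end{pmatrix}&&\text{on }\mathbb A_T.
\end{aligned}
$$
In both cases,
$$
(\Lambda(n)+n)W_n=2nI\qquad(n\ge0).\tag{2}
$$

Let $\rho=(\rho_j)_{j\le\ell}$ be a smooth real function on $\partial\Sigma$, of any sign, acting as a diagonal multiplier. Put
$$
Q_\rho=\Lambda-\rho,\qquad m(\rho)=\sum_j\hat\rho_j(0).
$$
Let $\operatorname{ind}Q_\rho$ be the number of negative eigenvalues of $Q_\rho$. It is the largest dimension of a subspace of $H^1$ on which $Q_\rho$ is negative definite, and it is nondecreasing in $\rho$.

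If $f=F|_{\partial\Sigma}$, the Steklov problem for $g$ is $\Lambda\phi=\sigma f\phi$. We write $\sigma_k(f)$ for its eigenvalues. Every smooth positive $f$ arises in this way. The potential $\rho=\sigma_k(f)f$ satisfies
$$
\operatorname{ind}Q_\rho\le k,\qquad 2\pi m(\rho)=\bar\sigma_k(g).\tag{3}
$$

**Crossing densities.** Let $\Sigma$ be long and put $s=s(\Sigma)$.

On $\mathbb M_\tau$, the crossing density is the constant $r=\coth\tau$. Modes $1$ and $2$ cross at $\tau_0$, and $\coth\tau\le\sqrt3\le2\tanh2\tau$ for $\tau\ge\tau_0$. Thus $\sigma_1(r)=1$ and $m(r)=s$.

On $\mathbb A_T$, a constant $r=\operatorname{diag}(r_1,r_2)$ satisfies
$$
\det(\Lambda(0)-r)=r_1r_2-\frac{r_1+r_2}T,\qquad
\det(\Lambda(1)-r)=1+r_1r_2-(r_1+r_2)\coth T.
$$
We call $r$ a crossing density if both vanish, that is, if
$$
r_1+r_2=s,\qquad r_1r_2=s/T.\tag{4}
$$
Positive solutions exist when $sT\ge4$. With $t=T/2$, this condition is $(t-\coth t)(t-\tanh t)\ge0$, so it holds for $T\ge T_0$.

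For such $r$, the matrix $\Lambda(1)-r$ is singular with positive trace, and $\Lambda(n)\ge\Lambda(1)$ for $n\ne0$. The singular matrix $\Lambda(0)-r$ is negative on $(1,1)$. So again $\sigma_1(r)=1$ and $m(r)=s$. These are the densities of the stretched catenoids of [KM].

Our main task is to prove the following.

**Proposition C.** *Let $k\ge1$, and let $\rho$ be smooth and real with*
$$
m(\rho)=k-1+s(\Sigma),\qquad \operatorname{ind}Q_\rho\le k.
$$
*Then $k=1$, $\Sigma$ is long, and $\rho$ is a crossing density.*

## 3. From Fourier modes to arbitrary densities

Let $H_{\ge d}$ and $H_{\le d}$ be the subspaces of $H^1(\mathbb T)$ with Fourier support in the indicated ranges. The first lemma is a version of the classical index formula for Toeplitz operators.

**Lemma 1.** *Partition $\{1,\dots,N\}=I_+\sqcup I_-$, and let $L_{\pm\infty}\subset\mathbb C^N$ be the corresponding coordinate subspaces. Let $L_n\subset\mathbb C^N$ be subspaces of dimension $|I_+|$ for $n\ge0$ and $|I_-|$ for $n<0$, with $L_n\to L_{\pm\infty}$ as $n\to\pm\infty$. Let $G_i$ be smooth unimodular functions on $\mathbb T$ of degrees $d_i$. In $H^1(\mathbb T;\mathbb C^N)$, put*
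$$
\begin{aligned}
\mathcal H&=\{h:\hat h(n)\in L_n\text{ for all }n\},\\
\mathcal G&=\{\nu:\nu_i\in G_iH_{\le0}\text{ for }i\in I_+,\ \ \nu_i\in\overline{G_i}H_{\ge0}\text{ for }i\in I_-\}.
\end{aligned}
$$
*Then the map $\mathcal H\oplus\mathcal G\to H^1$, $(h,\nu)\mapsto h-\nu$, is Fredholm of index $|I_+|+\sum d_i$. In particular, $\dim(\mathcal H\cap\mathcal G)\ge|I_+|+\sum d_i$.*

*Proof.* Let $\mathcal H_0$ be the space $\mathcal H$ for the choice $L_n=L_{+\infty}$ when $n\ge0$ and $L_n=L_{-\infty}$ when $n<0$. Choose isomorphisms $L_{\pm\infty}\to L_n$ that converge to the inclusions as $n\to\pm\infty$. They define a Fourier multiplier mapping $\mathcal H_0$ isomorphically onto $\mathcal H$. It differs from the inclusion of $\mathcal H_0$ by a compact operator. So we may assume $\mathcal H=\mathcal H_0$ and treat each coordinate separately.

Write $G=e^{id\theta}e^{\psi_+}e^{\psi_-}$ with smooth $\psi_+\in H_{\ge0}$ and $\psi_-\in H_{\le0}$. For a coordinate in $I_+$, multiplication by $e^{-\psi_+}$ takes the pair $(H_{\ge0},GH_{\le0})$ to $(H_{\ge0},H_{\le d})$, which has index $d+1$. For a coordinate in $I_-$, multiplication by $e^{\psi_-}$ takes $(H_{\le-1},\overline GH_{\ge0})$ to $(H_{\le-1},H_{\ge-d})$, which has index $d$. ∎

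Whenever we write $\hat\rho_j(0)=k_j+r_j$ with $k_j\in\mathbb Z$, we put
$$
G_j(\theta)=\exp\Big(i\int_0^\theta(\rho_j-r_j)\Big).
$$
This is a smooth unimodular function of degree $k_j$. As operators,
$$
(D-\rho_j)G_j=G_j(D-r_j),\qquad(-D-\rho_j)\overline{G_j}=\overline{G_j}(-D-r_j).\tag{5}
$$

We now couple mode $n$ to mode $n+1$. The coupling resembles the boundary map $(ae^{in\theta},be^{i(n+1)\theta})$ of an invariant minimal surface in [FSa] with consecutive frequencies.

Let $r=\operatorname{diag}(r_j)$ with $0<r_j<1$. Let $b=r^{1/2}$, and let $a$ be real diagonal with $a^2=I-r$. For $x,y\in\mathbb C^\ell$, make the orthogonal change of variables
$$
v=ax+by,\qquad u=bx-ay,
$$
and define
$$
B_n(x,y)=(\Lambda(n)-r)[x]+(\Lambda(n+1)-r)[y]-n|v|^2+(n+1)|u|^2.\tag{6}
$$

**Lemma 2.** *Suppose that for each $n\ge0$ the form $B_n$ is nonpositive on an $\ell$-dimensional subspace $L_n\subset\mathbb C^{2\ell}$, and that $L_n\to\{u=0\}$. If $\hat\rho_j(0)=k_j+r_j$ with $k_j\in\mathbb Z$, then*
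$$
\operatorname{ind}Q_{\rho+\delta}\ge\ell+\sum_jk_j\qquad\text{for every }\delta>0.
$$
*If every $B_n$ is negative definite on $L_n$, this also holds for $\delta=0$.*

*Proof.* The substitution $(x,y)\mapsto(y,-x)$ sends $(v,u)$ to $(-u,v)$, and $B_{-1-n}(y,-x)=B_n(x,y)$. For $n\ge0$, let $L_{-1-n}$ be the image of $L_n$ under this substitution. The sign hypothesis then holds for all $n\in\mathbb Z$, and $L_n\to\{v=0\}$ as $n\to-\infty$.

Let $x,y\in H^1(\mathbb T;\mathbb C^\ell)$. Since $|x_j|^2+|y_j|^2=|u_j|^2+|v_j|^2$ pointwise,
$$
Q_\rho[x]+Q_\rho[e^{i\theta}y]=\sum_nB_n(\hat x(n),\hat y(n))+(D-\rho+r)[v]+(-D-\rho+r)[e^{i\theta}u].
$$
The sum is nonpositive if $(\hat x(n),\hat y(n))\in L_n$ for all $n$. By (5), the last two terms are nonpositive if
$$
v_j\in G_jH_{\le0},\qquad u_j\in\overline{e^{i\theta}G_j}\,H_{\ge0}.
$$
Apply Lemma 1 in the coordinates $(v,u)$. These conditions hold on a space of dimension at least
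$$
\ell+\sum k_j+\sum(k_j+1)=2\Big(\ell+\sum k_j\Big).
$$
On this space $Q_{\rho+\delta}[x]+Q_{\rho+\delta}[e^{i\theta}y]$ is negative definite. Under the strict hypothesis this is also true for $\delta=0$. Since this form has index $2\operatorname{ind}Q_{\rho+\delta}$, the lemma follows. ∎

**Lemma 3.** *The nonstrict hypothesis of Lemma 2 holds, for a suitable $a$,*

- *on $\mathbb M_\tau$, if $r=1/(1+q)$;*
- *on $\mathbb A_T$, if $(1-r_1)(1-r_2)=q^2r_1r_2$.*

*Proof.* Take $a=\sqrt{1-r}$ in the first case and $a=\operatorname{diag}(\sqrt{1-r_1},-\sqrt{1-r_2})$ in the second. For every $n\ge0$, the assumption on $r$ implies that $U=aW_na$ and $V=bW_{n+1}b$ satisfy $U+V=I$. Put
$$
L_n=\{(W_naw,\,W_{n+1}bw):w\in\mathbb C^\ell\}.
$$
On $L_n$ we have $v=w$, so $\dim L_n=\ell$. Since $W_n\to I$, we have $L_n\to\{u=0\}$. Rewrite (6) as
$$
B_n=(\Lambda(n)+n)[x]+(\Lambda(n+1)+n+1)[y]+|ax|^2-|by|^2-(2n+1)|v|^2.
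$$
By (2), its value on $L_n$ is
$$
2nU[w]+(2n+2)V[w]+|w-Vw|^2-|Vw|^2-(2n+1)|w|^2=0.\qquad∎
$$

## 4. Proof of Proposition C for the Möbius band

Put $c=\sqrt3-1$, $p=1-c=e^{-2\tau_0}$ and $z=-q$. For $n\ge0$ let
$$
K_n=\Lambda(n)-n=-\frac{2nz^n}{1+z^n}.
$$

**Case 1: $q\le p$ (long bands).** For even $n$ we have $K_n\le0$. For odd $n$, the number $K_n=2n/(e^{2n\tau}-1)$ is positive and strictly decreasing in $n$. Hence $K_n<K_1$ for $n\neq1$.

Take $r=K_1=\coth\tau-1$, so that $m(\rho)=k+r$ and $G$ has degree $k$. By Lemma 1, $H_{\ge0}\cap GH_{\le0}$ has dimension at least $k+1$. On this space, (5) gives
$$
Q_\rho[\phi]=\sum_{n\ge0}(K_n-K_1)|\hat\phi(n)|^2+D[\overline G\phi],
$$
and both terms are nonpositive. Since $\operatorname{ind}Q_\rho\le k$, both vanish for some $\phi\ne0$. This $\phi$ is a constant multiple of both $e^{i\theta}$ and $G$. Hence $G=e^{i\theta}$, $k=1$ and $\rho\equiv1+r=\coth\tau$.

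It remains to exclude short bands, for which $m(\rho)=k+c$.

**Case 2: $q>p/c$.** Here $\delta=c-1/(1+q)>0$. Lemmas 2 and 3, applied to $\rho-\delta$, give $\operatorname{ind}Q_\rho\ge k+1$, a contradiction.

**Case 3: $p<q\le p/c$.** We verify the strict hypothesis of Lemma 2 with $r=c$ and $a=\sqrt p$. Note that $c>0.73$ and $q<0.37$. In the variables $X=bx$ and $Y=ay$, formula (6) becomes
$$
B_n=(2n+1)|X-Y|^2-\Big(1-\frac{K_n}c\Big)|X|^2+\Big(1+\frac{K_{n+1}}p\Big)|Y|^2.
$$
We exhibit a negative vector for each $n\ge0$.

For $n=0$, the coefficient of $|X|^2$ vanishes. So $B_0<0$ for $Y=1$ and large $X>0$.

For $n=1$, take $X=Y=1$. Then
$$
B_1=\frac{K_1}c+\frac{K_2}p=\frac{2q\,(q-p)(\sqrt3\,q-1)}{cp\,(1-q)(1+q^2)}<0.
$$

For $n\ge2$, take $X=2n+2$ and $Y=2n+1$. Put $R=(2n+1)^2$ and $\kappa=cq/p=(\sqrt3+1)q\in(c,1]$. Then $B_n=(2n+2)(e_n-1)$, where
$$
e_n=\frac{z^n}c\left(\frac{R\kappa}{1+z^{n+1}}-\frac{R-1}{1+z^n}\right).
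$$
We check that $e_n<1$.

- For $n=2$, monotonicity in $q$ gives
$$e_2\le\frac{q^2}{0.73}\Big(\frac{25}{1-q^3}-\frac{24}{1+q^2}\Big)<0.188\cdot5.23<1.$$
- For $n=3$, we have $e_3\le q^3(51-131q)/0.73$. The right side is largest at $q=153/524$, where it is less than $0.44$.
- For $n\ge4$, both $\kappa/(1+z^{n+1})$ and $(1-1/R)/(1+z^n)$ lie in $[0.7,1.02]$. Also $Rq^n\le81(0.37)^4<1.52$. Hence $|e_n|\le0.32\cdot1.52/0.73<1$.

The chosen lines converge to $\{X=Y\}=\{u=0\}$. Lemma 2 with $\delta=0$ gives $\operatorname{ind}Q_\rho\ge k+1$, a contradiction. ∎

## 5. Proof of Proposition C for the annulus

Put $s=s(\mathbb A_T)$. Write $\hat\rho_j(0)=k_j+r_j$ with $k_j\in\mathbb Z$ and $0<r_j\le1$, and set
$$
\varepsilon_j=1-r_j,\qquad P=r_1r_2,\qquad E=\varepsilon_1\varepsilon_2,\qquad Z=(1+r_1)(1+r_2).
$$

### Step 1. The fractional parts

Split $Q_\rho=A+C$, where
$$
A=\Lambda-\operatorname{diag}(D,-D),\qquad C=\operatorname{diag}(D-\rho_1,\,-D-\rho_2).
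$$
The symbol of $A$ has rank one:
$$
A(n)=\gamma_n^{-1}w_nw_n^{\top},\qquad w_n=(e^{-nT/2},-e^{nT/2})^\top.
$$
Apply Lemma 1 with $I_+=\{1\}$, $I_-=\{2\}$, the functions $G_1,G_2$, and $L_n=\ker A(n)=\mathbb C(1,e^{-nT})$. We obtain a pair $(\mathcal H,\mathcal G)$ of index $k_1+k_2+1$. The operator $A$ vanishes on $\mathcal H$, and $C$ is negative definite on $\mathcal G$ by (5). Therefore
$$
k_1+k_2+1\le\operatorname{ind}Q_\rho\le k.
$$
On the other hand, $k_1+k_2+r_1+r_2=k-1+s$, with $s>1$ and $r_1+r_2\le2$, so $k_1+k_2>k-2$. Hence
$$
k_1+k_2=k-1,\qquad r_1+r_2=s,\qquad P=s-1+E.\tag{7}
$$

We also have
$$
E\ge q^2P.\tag{8}
$$
Otherwise, by continuity, some $\vartheta\in(0,1)$ satisfies $(1-\vartheta r_1)(1-\vartheta r_2)=q^2\vartheta^2r_1r_2$. Lemmas 2 and 3, applied to $\rho-(1-\vartheta)r$ with small $\delta$, then give $\operatorname{ind}Q_\rho\ge k_1+k_2+2=k+1$, a contradiction.

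In particular $r_j<1$. By (5), $C:H^1\to L^2$ is invertible.

### Step 2. One inequality for each Fourier mode

Since $|G_j|=1$, Parseval's identity shows that
$$
\pi_j(r_j+l)=|\hat G_j(l)|^2\qquad(l\in\mathbb Z)
$$
defines a probability measure on $r_j+\mathbb Z$. We claim that
$$
\gamma_n\le e^{nT}\int\frac{d\pi_1(x)}{x+n}+e^{-nT}\int\frac{d\pi_2(x)}{x-n}\qquad(n\in\mathbb Z).\tag{9}
$$

Put
$$
w=w_{-n}e^{-in\theta},\qquad \xi=\frac{\gamma_n}{|w_{-n}|^2}\,w,\qquad\eta=-C^{-1}w.
$$
Then $w\perp\mathcal H$, $A\xi=w$ and $\langle w,\xi\rangle=\gamma_n$. By (5), the right side of (9) equals $-C^{-1}[w]$. So we must show that
$$
\Theta:=\langle w,\xi-\eta\rangle=\gamma_n+C^{-1}[w]\le0.
$$

Consider the triples $(h,\nu,\alpha)\in\mathcal H\oplus\mathcal G\oplus\mathbb C$ with
$$
h+\alpha\xi=\nu+\alpha\eta=:\phi.
$$
They form the kernel of a Fredholm operator of index $k_1+k_2+2=k+1$, so they form a space of dimension at least $k+1$. For such a triple, $\nu=h+\alpha(\xi-\eta)$, so $\langle\nu,w\rangle=\alpha\Theta$. Hence
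$$
A[\phi]=|\alpha|^2\gamma_n,\qquad C[\phi]=C[\nu]-2|\alpha|^2\Theta+|\alpha|^2C^{-1}[w],
$$
and therefore
$$
Q_\rho[\phi]=C[\nu]-|\alpha|^2\Theta.
$$
If $\Theta>0$, this is negative for every nonzero triple, because $\nu=0$ and $\alpha=0$ force $h=0$. The map from triples to $\phi$ is then injective, and $\operatorname{ind}Q_\rho\ge k+1$. This contradiction proves (9).

Since $1/x\le1/r_j$ on $r_j+\mathbb Z$, the case $n=0$ gives
$$
P\le s/T.\tag{10}
$$

### Step 3. Combining the crossing modes

The modes that cross at the catenoid are $n=0,\pm1$. We add the corresponding inequalities (9) with the positive weights
$$
\omega_0=\lambda P,\qquad\omega_1=\frac{(1+r_1)\varepsilon_2}{2\sinh T},\qquad\omega_{-1}=\frac{(1+r_2)\varepsilon_1}{2\sinh T},
$$
where
$$
\lambda=\frac1T\quad(T\ge T_0),\qquad\lambda=\frac{T_0}{\sinh T_0\,\sinh T}\quad(T<T_0).
$$
The result is
$$
\lambda PT+1-P\le\int F_1\,d\pi_1+\int F_2\,d\pi_2.\tag{11}
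$$
Here, for $\{i,j\}=\{1,2\}$ and $\mu=(1-q^2)\lambda P$,
$$
(1-q^2)F_i(x)=\frac\mu x+\frac{(1+r_i)\varepsilon_j}{x+1}+\frac{q^2(1+r_j)\varepsilon_i}{x-1}.
$$

**Claim.** *On $r_i+\mathbb Z$, the function $F_i$ has its unique maximum at $r_i$.*

The function $F_i$ is positive and decreasing on $(1,\infty)$, and negative on $(-\infty,-1)$. So it suffices to compare $r_i$ with $r_i\pm1$. Direct subtraction gives
$$
(1-q^2)r_i(1+r_i)\big[F_i(r_i)-F_i(r_i+1)\big]=\mu+\varepsilon_j\frac{r_i(1+r_i)}{2+r_i}-q^2Z,\tag{12}
$$
$$
(1-q^2)r_i\varepsilon_i\big[F_i(r_i)-F_i(r_i-1)\big]=\mu-E-q^2\frac{(1+r_j)r_i\varepsilon_i}{1+\varepsilon_i}\ge\mu-E-\frac{q^2}2.\tag{13}
$$
We show that both are positive.

*Long annuli.* By (10) and the definition of $s$,
$$
E-q^2Z=(1-q^2)(1+P-s\coth T)\le0.
$$
Thus $E\le q^2Z<4q^2$. By (7),
$$
P>s-1>1-\frac1s=\frac1T-\frac{2q^2}{1-q^2}.
$$
Since $T>2$, we have $q^2<2Tq^2<T^2q^2<4e^{-4}<0.08$. Therefore
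$$
\mu>\frac{1-q^2-2Tq^2}{T^2}>\frac{0.84}{T^2}>10q^2,
$$
and (12) and (13) are positive.

*Short annuli.* Here $5/3<s<1.67$. By (7),
$$
r_i>\tfrac23,\qquad\varepsilon_i<\tfrac13,\qquad P>\tfrac23,\qquad E<\tfrac1{36},\qquad Z\le(1+s/2)^2<3.37.
$$
By (8), $q^2\le E/(s-1+E)<1/25$ and $\varepsilon_j\ge q^2P/\varepsilon_i>2q^2$. Also $q>e^{-2.4}>0.09$. Since $T_0/\sinh T_0=t_0^2-1$,
$$
\mu=2(t_0^2-1)Pq>0.58\,q.
$$
Using $r_i(1+r_i)/(2+r_i)>5/12$, we see that (12) exceeds
$$
0.58q+\tfrac56q^2-3.37q^2>q(0.58-2.54q)>0.
$$
Similarly, (13) exceeds $0.48q-1/36>0$. The claim is proved.

### Step 4. Conclusion

A direct computation gives $F_1(r_1)+F_2(r_2)=\lambda s+2-s\coth T$. By (11) and the claim,
$$
0\le\Gamma:=\lambda(s-TP)+1+P-s\coth T.\tag{14}
$$

Suppose $T<T_0$. Then $\lambda T<1$, so $\Gamma$ is increasing in $P$. We have $P\le s^2/4=s/T_0$ and $1+s/T_0=s\coth T_0$. Hence
$$
\Gamma\le s\Big(\lambda\frac{T_0-T}{T_0}+\coth T_0-\coth T\Big)
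=s\,\frac{(T_0-T)-\sinh(T_0-T)}{\sinh T_0\,\sinh T}<0,
$$
which contradicts (14).

Thus $T\ge T_0$, and $\Gamma=1-s(\coth T-1/T)=0$. So every inequality used to derive (14) is an equality. By the claim, each $\pi_j$ is the point mass at $r_j$. Then $G_j$ is constant, $\rho_j\equiv r_j$ and $k_j=0$. By (7), $k=1$. Equality in (9) for $n=0$ gives $P=s/T$, so (4) holds. ∎

## 6. Proofs of the theorems

**The upper bound and equality.** Let $\rho$ be as in (3), and suppose $m(\rho)>k-1+s(\Sigma)$. Choose a smooth $\rho'\le\rho$ that is not locally constant and has $m(\rho')=k-1+s(\Sigma)$. Then $\operatorname{ind}Q_{\rho'}\le k$, contradicting Proposition C. This proves (1). The equality statement follows from Proposition C and the computation for crossing densities in §2.

**Sharpness.** Let $\sigma_k^*(\Sigma)$ be the supremum of $\bar\sigma_k$ over the conformal class. It is known [P] that
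$$
\sigma^*_{k+1}(\Sigma)\ge\sigma^*_k(\Sigma)+2\pi.\tag{15}
$$
We include a short proof in our setting.

For $0<\zeta<1$, let $\Pi_\zeta=(1-\zeta^2)/|e^{i\theta}-\zeta|^2$ on the first boundary circle, extended by zero to the second if there is one. Let $\operatorname{Var}_\zeta$ denote the variance with respect to the probability measure $\Pi_\zeta\,d\theta/2\pi$. Fourier series and the Möbius invariance of the Dirichlet integral on the disk give
$$
\operatorname{Var}_\zeta(\phi)\le|D|[\phi].
$$
As $\zeta\to1$, $\operatorname{Var}_\zeta(\phi)\to0$ for smooth $\phi$, and hence for each fixed $\phi\in H^{1/2}$.

Fix $f>0$ with $\sigma_k(f)>1$, and fix $0<\beta<1$. Let $\mathcal V\subset H^{1/2}$ be the $L^2(f)$-orthogonal complement of the eigenfunctions for $\sigma_0,\dots,\sigma_{k-1}$. Then $Q_f$ is positive definite on $\mathcal V$. We claim that for $\zeta$ near $1$, the form $Q_{f+\beta\Pi_\zeta}$ is positive definite on
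$$
\{\phi\in\mathcal V:\langle\phi,\Pi_\zeta\rangle=0\}.
$$

If not, take counterexamples $\phi_n$ of unit $H^{1/2}$ norm, with $\zeta_n\to1$. Along a subsequence, $\phi_n=\phi+\psi_n$, where $\phi\in\mathcal V$ and $\psi_n\to0$ weakly in $H^{1/2}$ and strongly in $L^2$. Since $\Lambda-|D|$ is bounded on $L^2$,
$$
Q_f[\phi_n]=Q_f[\phi]+|D|[\psi_n]+o(1).
$$
Since $\sqrt{\operatorname{Var}_\zeta}$ is a seminorm,
$$
\Pi_{\zeta_n}[\phi_n]=\operatorname{Var}_{\zeta_n}(\phi_n)\le|D|[\psi_n]+o(1).
$$
Thus $Q_f[\phi]+(1-\beta)|D|[\psi_n]\le o(1)$. This forces $\phi_n\to0$ in $H^{1/2}$, a contradiction.

The subspace in the claim has codimension at most $k+1$, so $\sigma_{k+1}(f+\beta\Pi_\zeta)>1$. Hence $\sigma_{k+1}^*\ge2\pi(m(f)+\beta)$. Letting $\beta\to1$ and $2\pi m(f)\to\sigma_k^*$ proves (15).

If $\Sigma$ is long, a crossing density gives $\sigma_1^*\ge2\pi s(\Sigma)$. By (15) and (1),
$$
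\sigma_k^*(\Sigma)=2\pi\big(k-1+s(\Sigma)\big)
$$
for every $k$. This proves Theorem B.

Finally, $s$ attains its maxima $2/t_0$ and $\sqrt3$ on the long surfaces $\mathbb A_{T_0}$ and $\mathbb M_{\tau_0}$, and (1) is strict for $k\ge2$. This proves Theorem A. ∎
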